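\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{addendum}[theorem]{Addendum}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\TT}{\mathbb T}
\newcommand{\CE}{\mathcal E}
\newcommand{\CA}{\mathcal A}
\newcommand{\Av}{\mathbf E}
\newcommand{\Su}{\mathbf S}
\newcommand{\hh}{\hat h}
\newcommand{\Kt}{K_{\mathrm{tors}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Ker}{Ker}
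\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{The relative Lehmer problem for an elliptic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the relative Lehmer conjecture for non-isotrivial elliptic curves
over complex function fields: the canonical height of a point of infinite
order is at least $c/D$, where $D$ is its degree over the field generated by
\emph{all} torsion points. The constant $c>0$ is absolute.
\end{abstract}

\maketitle

\section{Introduction}

Lehmer's problem for an elliptic curve~$E$ over a field~$K$ asks for a lower
bound $c/[K(P):K]$ on the canonical height of a point~$P$ of infinite order.
According to the stronger \emph{relative} conjecture, due to David, only the
degree of~$P$ over the infinite extension generated by the torsion of~$E$
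should matter. (See~\cite[Conjecture~1.3]{Ratazzi}, where it is stated over
number fields and with an arbitrarily small loss in the exponent.)

In this paper, we prove the relative conjecture for elliptic curves over
function fields of characteristic zero. There is no loss in the exponent, and
the constant depends on neither the curve nor the field.

\subsection{Principal results}\label{s.results}
Let $K$ be the function field of a complex algebraic curve, and let $E/K$ be
an elliptic curve which is \emph{non-isotrivial}, i.e., $j(E)\notin\CC$. For
a finite extension $L/K$ and a point $P\in E(L)$, put
\[
\hh_L(P):=\frac12\lim_{n\to\infty}\frac{\deg_Lx(nP)}{n^2},\qquad
\hh_K(P):=\frac{\hh_L(P)}{[L:K]},
\]
where $x$ is a Weierstra{\ss} coordinate. Thus, $\hh_K$ is a quadratic form on
$E(\bar K)$, and $2\hh_K$ is the usual form on the Mordell--Weil lattice of
the elliptic surface defined by~$E$.

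Denote by $\Kt$ the field generated over~$K$ by all torsion points of~$E$. Its
Galois group is a subgroup $G\subset\SL(2,\Zh)$, namely, the closure of the
monodromy group of the surface. We call $\iota(E):=[\SL(2,\Zh):\pm G]$ the
\emph{index} of~$E$. Our main result is proved in \S\ref{s.main}.

\begin{theorem}\label{th.main}
There is an absolute constant $c>0$ such that, for any $K$ and~$E$ as above
and any point $P\in E(\bar K)$ of infinite order, one has
\[
\hh_K(P)\ge\frac{c\,\iota(E)}{[\Kt(P):\Kt]}.
\]
\end{theorem}

By the Lefschetz principle, $\CC$ can be replaced with any algebraically closed
field of characteristic zero. The constant is effective, but we do not compute
it. The following special case deserves a separate statement.

\begin{corollary}\label{cor.B}
Each point $P\in E(\Kt)$ of infinite order has height at least
$c\,\iota(E)$. In particular, this bound holds for each non-torsion section of
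a non-isotrivial elliptic surface, whatever the genus of the base.\qed
\end{corollary}

\begin{remark}[function fields]
Theorem~\ref{th.main} contains the characteristic zero case of the ordinary
Lehmer conjecture~\cite[Conjecture~1]{Silverman.Lehmer}. The closest earlier
result is Silverman's bound
$\hh_K(P)\ge c\,(\deg j(E))^{-2}[K(P):K]^{-2}$,
see~\cite{Silverman.Lehmer}, obtained by the method of~\cite{HS.Lehmer}.
The bounds of Lang's type found in \cite{HS.Lang,LooperYap,GaoGu} depend on
the base curve. (The exponent~$1$ for the ordinary problem is announced in the
preprint~\cite{Pacheco}. However, the argument given there also bounds the
order of the torsion by~$24$ over every base, which fails over the modular
curves $X(N)$, $N\ge5$.) We know of no earlier bound in terms of the degree
over~$\Kt$.
\end{remark}

\begin{remark}[number fields]
The relative problem originates in \cite{AD,AZ}, where the multiplicative
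group is treated. Up to logarithmic factors, David's conjecture is proved in
\cite{Ratazzi,Carrizosa} in the presence of complex multiplication, where the
torsion field is virtually abelian. For elliptic curves over~$\Q$, a
counterpart of Corollary~\ref{cor.B} is due to Habegger~\cite{Habegger}. For
the ordinary problem and a non-integral $j$-invariant, David~\cite{David}
obtained the exponent $15/8$, again up to logarithms.
\end{remark}

\begin{addendum}\label{ad.sharp}
Theorem~\ref{th.main} is sharp up to the value of~$c$\textup: the opposite
inequality, with another absolute constant, holds in examples where both the
index and the degree are arbitrarily large. In positive characteristic, the
theorem is false, even if $c$ is allowed to depend on~$E$.
\end{addendum}

For the proof, see \S\ref{s.sharp}.

\subsection{Open problems}
We use in an essential way the fact that a point of~$E$ is a divisor. For this
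reason, we do not obtain the exponent $1/g$ predicted by David's conjecture in
dimension $g\ge2$, not even for $E\times E$. Another natural question is
whether $\Kt$ can be enlarged to the field generated by all division points
of~$E(K)$. This field does not inherit the action of isogenies on which our
proof is based.

\subsection{Contents of the paper}
In \S\ref{S.universal}, we pass to the universal elliptic curve and assign to
each Galois orbit~$X$ a function $\widehat X\in L^2(\Zh^2)$, which records the
components of the singular fibers met by~$X$. The functions assigned to
distinct orbits of small height have almost non-positive inner products (see
\S\ref{s.transform}), and isogenies act by linear changes of the variable (see
\S\ref{s.isogenies}). The main theorem is restated in these settings as
Theorem~\ref{th.universal}.

In \S\ref{S.theta}, we show that, for an orbit of small height, the norm
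of~$\widehat X$ cannot be small. To this end, we consider the theta functions
vanishing on~$X$ and estimate in two ways the speed at which this subspace
moves as the fiber varies.

Theorem~\ref{th.universal} is proved in \S\ref{S.proof}. We fix one large
prime~$p$, reduce the level of~$\widehat X$ at~$p$ (see \S\ref{s.descent}), and
then find two isogenies of different degrees that take~$X$ to the same orbit
(see \S\ref{s.end}). This is possible only if the height is zero.

Throughout, $e(z):=\exp(2\pi iz)$, and $B_2$ is the $1$-periodic function equal
to $\alpha^2-\alpha+\frac16$ for $\alpha\in[0,1]$, so that
\begin{equation}\label{eq.B2}
B_2(\alpha)=\sum_{k\ne0}\frac{e(k\alpha)}{2\pi^2k^2}.
\end{equation}
The letter~$C$ stands for various positive absolute constants.

\section{The universal elliptic curve}\label{S.universal}

The standard facts on modular curves recalled in the first two subsections
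are found in \cite[Chapters 1 and~6]{Shimura} and~\cite{KM}. For Tate curves
and local heights, see \cite[Chapters V and~VI]{Silverman.book}
and~\cite{Tate}.

\subsection{The modular tower}\label{s.tower}
For $N\ge3$, let $F_N$ be the function field of the modular curve $X(N)$
over~$\CC$. Put $F:=\bigcup_NF_N$ and fix an algebraic closure~$\bar F$. Denote
by~$\CE$ the universal elliptic curve. It is defined over each~$F_N$, and its
fiber over a point $\tau=x+iy$ of the upper half-plane~$\HH$ is
$\CE_\tau=\CC/(\Z\tau+\Z)$. All torsion points of~$\CE$ are defined over~$F$.
We identify them with the column vectors $t\in\TT:=(\Q/\Z)^2$ via
$t\mapsto t_1\tau+t_2$.

The field~$F$ is generated over~$\CC$ by~$j$ and the values of the Weber
function at the nonzero torsion points. (The Weber function is the
$x$-coordinate normalized so as to be invariant under isomorphisms.) The
action on these values identifies $\Gal(F/\CC(j))$ with $\SL(2,\Zh)/{\pm1}$.

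The curve~$\CE$ has the following universal property. Let $E'$ be an elliptic
curve over a field $L\supset\CC$, with $j(E')\notin\CC$, and let
$\TT\to E'(L)_{\mathrm{tors}}$ be an isomorphism, referred to as a
\emph{marking}. Then $E'$ and its marking are obtained from~$\CE$ by the base
change along an embedding $\sigma\colon F\to L$ such that $\sigma(\CC)=\CC$. If
the marking respects the Weil pairing, this is the modular interpretation
of~$X(N)$, and $\sigma$ is $\CC$-linear. In general, the two pairings differ by
an element of $\Zh^\times$, and we first twist the inclusion $\CC\subset L$ by
an automorphism of~$\CC$ acting appropriately on the roots of unity.

For a point $P\in\CE(L)$, where $L$ is a finite extension of some~$F_N$, we use
the normalized height
\[
h(P):=\hh_L(P)/[L:\CC(j)],
\]
which does not depend on~$L$. It vanishes only at the torsion points.

\begin{theorem}\label{th.universal}
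There is a constant $\varepsilon_1>0$ such that
$h(P)>\varepsilon_1/[F(P):F]$ for each point $P\in\CE(\bar F)$ of infinite
order.
\end{theorem}

The proof of this theorem is completed in \S\ref{s.end}.

\subsection{Cusps}\label{s.cusps}
By a \emph{cusp} of~$\bar F$ we mean a valuation~$w$ of~$\bar F$, trivial
on~$\CC$ and such that $w(j)=-1$, together with one of the two Tate
uniformizations $\CE\cong\mathbb G_m/q^\Z$ over the completion. A cusp defines
a homomorphism
\[
\alpha_w\colon\CE(\bar F)\to\Q/\Z,\qquad\zeta\bmod q^\Z\mapsto w(\zeta)/w(q).
\]
Analytically, if the cusp is placed at $\tau=i\infty$ and a point~$P$ is given
by a function $z(\tau)$, then $\im z(\tau)/y$ tends to (a lift of)
$\alpha_w(P)$ as $y\to\infty$, uniformly in~$x$.

The restriction of~$\alpha_w$ to~$\TT$ has the form $t\mapsto ut$, where
$u\in\Zh^2$ is a primitive row vector, called the \emph{direction} of~$w$.
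Each primitive vector is a direction. The curve~$\CE$ is semistable over
$X(N)$; its singular fibers are all of type~$\mathrm I_N$, and they are
indexed by the pairs $\pm u\bmod N$. Hence, two cusps whose directions are
congruent modulo~$N$ are conjugate under $\Gal(\bar F/F_N)$, and two cusps with
the same direction are conjugate under $\Gal(\bar F/F)$.

\subsection{The transform of a cycle}\label{s.transform}
A \emph{cycle} is a nonempty finite subset $X\subset\CE(\bar F)$ invariant
under $\Gal(\bar F/F)$; it is an \emph{orbit} if the action is transitive. We
put $h(X):=\sum_{P\in X}h(P)$. Each cycle is invariant under
$\Gal(\bar F/F_N)$ for some $N\ge3$; in this case, we say that $X$ has
\emph{level}~$N$.

Equip $\Zh^2$ with the Haar probability measure. For an integer $k\ge1$, the
set of vectors $ku$ with $u$ primitive has measure $6/(\pi^2k^2)$. These sets
are disjoint, and their union has full measure.

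\begin{definition}
The \emph{transform} of a cycle~$X$ is the function
$\widehat X\in L^2(\Zh^2)$ given by
\[
\widehat X(ku):=\sum_{P\in X}e\bigl(k\alpha_w(P)\bigr),
\]
where $w$ is any cusp of direction~$u$.
\end{definition}

If $X$ has level~$N$, then $\widehat X(ku)$ depends only on~$k$ and
$u\bmod N$. The next lemma is a form of the Fourier averaging of Hindry and
Silverman~\cite{HS.Lehmer}.

\begin{lemma}\label{lem.product}
For two cycles $X$ and~$X'$, the inner product
$\langle\widehat X,\widehat{X'}\rangle$ is real and
\[
\langle\widehat X,\widehat{X'}\rangle\le
|X\cap X'|+24\bigl(|X'|\,h(X)+|X|\,h(X')\bigr).
\]
\end{lemma}

\begin{proof}
Switching to the other uniformization changes the signs of~$u$ and~$\alpha_w$.
Hence, by~\eqref{eq.B2}, the inner product is the average, over all
directions, of the sum $6\sum B_2(\alpha_w(P-P'))$, where $P\in X$ and
$P'\in X'$. Let $N$ be a common level, and let $L\supset F_N$ be a finite
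extension over which all points involved are defined. Assign to each pole~$v$
of~$j$ in~$L$ the weight $p_v:=\ord_v(1/j)/[L:\CC(j)]$. The weights add up
to~$1$, and all cusps of $X(N)$ receive the same total weight. Therefore,
\[
\langle\widehat X,\widehat{X'}\rangle=
\sum_{P,P'}\,6\sum_vp_vB_2\bigl(\alpha_v(P-P')\bigr).
\]
A pair $P=P'$ contributes~$1$. The local height of a nonzero point is
non-negative at each place of good reduction, and it is at least
$\frac12B_2(\alpha_v)\ord_v(1/j)$ at a pole~$v$, see
\cite[Theorems VI.4.1 and~VI.4.2]{Silverman.book}. Hence, a pair $P\ne P'$
contributes at most $12h(P-P')\le24(h(P)+h(P'))$.
\end{proof}

\subsection{Isogenies}\label{s.isogenies}
Consider a matrix $g\in\Mat_2(\Zh)$ whose kernel in~$\TT$ is finite, and denote
the order of this kernel by $\delta(g)$. The following lemma lifts to~$\CE$
Shimura's action of adelic matrices on modular functions.

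\begin{lemma}\label{lem.isogeny}
There is an endomorphism $[g]$ of the group $\CE(\bar F)$ such that\textup:
\begin{enumerate}
\item $[g]$ restricts to~$g$ on~$\TT$, and $\Ker[g]=\Ker g$\textup;
\item $[g]$ maps each orbit onto an orbit\textup;
\item $h([g]P)=\delta(g)h(P)$ for each point~$P$\textup;
\item if $[g]$ is injective on a cycle~$X$ and $t\in\TT$, then the transform
of $[g]X+t$ is the function $\xi\mapsto e(\xi t)\widehat X(\xi g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The isogeny $\varphi\colon\CE\to E':=\CE/\Ker g$ is defined over~$F$, and the
rule $gt\mapsto\varphi(t)$ is a marking of~$E'$. Let $\sigma\colon F\to F$ be
the embedding given by the universal property. Then $E'$ and its torsion
points are defined over $\sigma(F)$. Since $\CE$ is a quotient of~$E'$ by a
finite subgroup, the field $\sigma(F)$ contains the generators of~$F$ listed
in \S\ref{s.tower}. Thus, $\sigma$ is an automorphism. Extend it to~$\bar F$,
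obtaining a group isomorphism $\sigma\colon\CE(\bar F)\to E'(\bar F)$, and put
$[g]:=\sigma^{-1}\circ\varphi$. Statement~(1) is immediate, and (2) holds
because $\sigma$ normalizes $\Gal(\bar F/F)$.

Since $\sigma(\CC)=\CC$, the map~$\sigma$ preserves the degrees of functions.
Hence, for a sufficiently large function field $L\subset\bar F$, one has
\[
h([g]P)=\frac{\hh_L(\varphi P)}{\deg_Lj(E')}
=\delta(g)\,\frac{\hh_L(P)}{\deg_Lj(E')}.
\]
For a semistable curve, the degree of the $j$-invariant is $12$ times that of
the Hodge bundle, and in characteristic zero the latter is an isogeny
invariant. Thus, $\deg_Lj(E')=\deg_Lj$, which proves~(3).

Let $w$ be a cusp of direction~$u$. It is carried by~$\sigma$ to a
valuation~$w'$ equipped with a Tate uniformization
$E'\cong\mathbb G_m/(q')^\Z$. The isogenous curve~$\CE$ is also a Tate curve
$\mathbb G_m/q^\Z$ at~$w'$, and $\varphi$ is induced by $\zeta\mapsto\zeta^a$,
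where $q^a=(q')^b$ for some integers $a,b$, see~\cite{Tate}. Choose the
uniformization of~$\CE$ so that $a,b>0$. Then $w'$ becomes a cusp (after
rescaling), and $\alpha_w\circ[g]=b\,\alpha_{w'}$. Restricting this identity
to~$\TT$, we get $ug=bu'$, where $u'$ is the direction of~$w'$. Therefore,
\[
\sum_{P\in X}e\bigl(k\alpha_w([g]P+t)\bigr)=e(kut)\widehat X(kbu')
=e(kut)\widehat X(kug).\qedhere
\]
\end{proof}

\section{Theta functions}\label{S.theta}

By Lemma~\ref{lem.product}, a cycle of bounded height has
$\|\widehat X\|^2=O(|X|)$. This section is devoted to the opposite estimate.

\begin{proposition}\label{prop.norm}
There are absolute constants $\varepsilon_0,c_0\in(0,1)$ such that, for each
cycle~$X$ with $h(X)\le\varepsilon_0$, one has $\|\widehat X\|^2\ge c_0|X|$.
\end{proposition}

\subsection{The set-up}\label{s.theta}
Fix a cycle~$X$ of level~$N$ and let $D:=|X|$. Denote by~$\Av$ the mean value
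over $Y:=\Gamma(N)\backslash\HH$ with respect to the hyperbolic area. The
Laplacian $\Delta=y^2(\partial_x^2+\partial_y^2)$ and the gradient~$\nabla$
refer to the variable~$\tau$ and to the hyperbolic metric. Matrices are
equipped with the Hilbert--Schmidt norm. On a fiber~$\CE_\tau$, we use the real
coordinates given by $z=\alpha\tau+\beta$ and the probability measure
$d\mu=d\alpha\,d\beta$.

The cycle~$X$ specializes to a divisor of degree~$D$ in each fiber~$\CE_\tau$.
Locally, represent its points by numbers $z_1,\dots,z_D\in\CC$ whose symmetric
functions are holomorphic in~$\tau$, and put
\[
R(\tau):=\frac{4\pi}{y}\sum_i(\im z_i)^2.
\]
This function is subharmonic, and another choice of representatives changes it
by a harmonic function. The positive measure $\Delta R$ on~$Y$ is a multiple
of the direct image of the Betti form. Since the canonical height of a section
is the integral of this form, see~\cite[Theorem~3.2]{CDMZ}, we have
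\begin{equation}\label{eq.Betti}
\Av(\Delta R)\le C\,h(X).
\end{equation}

For an even integer $n>0$, let $\Theta_n(\tau)$ be the space of entire
functions~$s$ such that $s(z+1)=s(z)$ and $s(z+\tau)=e(-nz-n\tau/2)s(z)$. Define
the pointwise norm by $|s|_n^2:=(2ny)^{1/2}e^{-2\pi ny\alpha^2}|s|^2$. The
functions
\[
\theta_{n,l}(z):=\sum_{r\equiv l\bmod n}e\Bigl(\frac{r^2\tau}{2n}+rz\Bigr),
\qquad l\in\Z/n,
\]
constitute an orthonormal basis with respect to $\int|s|_n^2\,d\mu$. Consider
also
\[
\vartheta(z):=e(\tau/12)\bigl(e(z/2)-e(-z/2)\bigr)
\prod_{k\ge1}\bigl(1-e(k\tau+z)\bigr)\bigl(1-e(k\tau-z)\bigr)
\]
and $\lambda(z):=e^{-2\pi y\alpha^2}|\vartheta(z)|^2$. Then
$-\frac12\log\lambda$ is the N\'eron function of~$\CE_\tau$, see
\cite[Theorem~VI.3.4]{Silverman.book}. In particular, $\lambda$ is
\emph{intrinsic}, i.e., it depends on the elliptic curve only rather than
on~$\tau$. The product expansion shows that
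\begin{equation}\label{eq.lambda}
\lambda(z)\le C\exp\bigl(-2\pi yB_2(\alpha)\bigr)\quad\text{for }y\ge1.
\end{equation}
Division by~$\vartheta^n$ identifies $\Theta_n(\tau)$ with the space of elliptic
functions with at most an $n$-fold pole at the origin. Hence, this space is
also intrinsic, and so is the pointwise norm, up to a factor independent
of~$z$.

Let $A\ge96$ be an even integer, to be fixed in \S\ref{s.lower}, and put
\[
m:=AD,\qquad n:=m-2D,\qquad
\Phi(z):=\prod_i\vartheta(z-z_i)\vartheta(z+z_i)\in\Theta_{2D}(\tau).
\]
In the theta bases, the multiplication by~$\Phi$ is a locally defined
holomorphic matrix $M(\tau)\colon\CC^n\to\CC^m$ of rank~$n$. Its image is
independent of the choices made. Denote by $\Pi(\tau)$ the orthogonal projector
of~$\CC^m$ onto the orthogonal complement of this image. It is a smooth
function on~$\HH$, and
\begin{equation}\label{eq.rank}
\|\Pi\|^2=\tr\Pi=2D.
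\end{equation}

\subsection{The upper bound}
The next lemma bounds the energy of~$\Pi$ by the height and a boundary term.
(Boundary terms of this kind are studied in~\cite{BKK}.)

\begin{lemma}\label{lem.upper}
The function $\|\nabla\Pi\|^2$ descends to~$Y$, and
\[
\Av\|\nabla\Pi\|^2\le
C\bigl(\|\widehat X\|+\|\widehat X\|^2+m\,h(X)\bigr).
\]
\end{lemma}

\begin{proof}
Consider the function
\[
\rho(z):=\prod_i\lambda(z-z_i)\lambda(z+z_i)
=e^{-R}e^{-4\pi Dy\alpha^2}|\Phi(z)|^2.
\]
Let $H(\tau)$ be the matrix of the Hermitian form $\int\rho|s|_n^2\,d\mu$ in the
basis $\theta_{n,l}$, and let $\Psi:=\log\det H$. Since the basis is
orthonormal, $\Psi$ is intrinsic; thus, it is a continuous function on~$Y$. On
the other hand, $\Psi=\log\det(M^*M)-nR+\mathrm{const}$. Differentiating
$1-\Pi=M(M^*M)^{-1}M^*$, with $M':=\partial_\tau M$, we get
$-\partial_\tau\Pi=\Pi M'(M^*M)^{-1}M^*$ and
\[
\partial_\tau\partial_{\bar\tau}\log\det(M^*M)
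=\tr\bigl((M^*M)^{-1}(M')^*\Pi M'\bigr)=\|\partial_\tau\Pi\|^2.
\]
As $\Pi$ is Hermitian, it follows that
\begin{equation}\label{eq.curvature}
\Delta\Psi=\|\nabla\Pi\|^2-n\,\Delta R,
\end{equation}
which proves the first assertion.

Place a cusp~$w$ of direction~$u$ at $\tau=i\infty$ and let
\[
v(\alpha):=-2\pi\sum_{P\in X}
\bigl(B_2(\alpha-\alpha_w(P))+B_2(\alpha+\alpha_w(P))\bigr).
\]
This is a periodic Lipschitz function with mean value zero, and
\eqref{eq.B2} gives us
\begin{equation}\label{eq.v}
\int_0^1|v'|^2\le32\sum_{k\ge1}k^{-2}|\widehat X(ku)|^2.
\end{equation}
By~\eqref{eq.lambda}, one has $\log\rho\le yv(\alpha)+o(y)$ as $y\to\infty$,
uniformly in $x$ and~$z$. Integrating over~$\beta$ first, we obtain
\[
H_{ll}\le e^{o(y)}\int_\R
\exp\Bigl(yv(\alpha)-2\pi ny\bigl(\alpha+\tfrac ln\bigr)^2\Bigr)\,d\alpha.
\]
Hence, by Hadamard's inequality, $\Psi\le\kappa_wy+o(y)$, where
\[
\kappa_w:=\sum_{l=1}^n\,\max_{\alpha\in\R}
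\Bigl(v(\alpha)-2\pi n\bigl(\alpha+\tfrac ln\bigr)^2\Bigr).
\]
Let $V$ be the uncentered Hardy--Littlewood maximal function of~$v'$, so that
$v(\alpha)\le v(t)+|\alpha-t|V(t)$ for all $\alpha,t$. Whenever
$|t+l/n|\le1/(2n)$, the $l$-th maximum above does not exceed
\[
v(t)+\frac{V(t)}{2n}+\frac{V(t)^2}{8\pi n}.
\]
Average this bound over such~$t$ and sum over~$l$. The terms $v(t)$ cancel, and
we get
\[
\kappa_w\le\frac12\int_0^1V+\frac1{8\pi}\int_0^1V^2.
\]
Now, the maximal inequality $\int_0^1V^2\le C\int_0^1|v'|^2$,
together with~\eqref{eq.v} and the Cauchy--Schwarz inequality, shows that the
average $\bar\kappa$ of~$\kappa_w$ over the cusps of $X(N)$ is at most
$C(\|\widehat X\|+\|\widehat X\|^2)$.

By~\eqref{eq.curvature}, the measure $\Delta\Psi$ is the difference of a
positive measure and a finite one. Therefore, at each cusp, the $y$-derivative
of the mean value of~$\Psi$ over the horocycle has a limit in
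$(-\infty,\infty]$. This limit cannot exceed~$\kappa_w$. There are $d/N$ cusps,
each of width~$N$, where $d:=[F_N:\CC(j)]$, and the area of~$Y$ is $\pi d/3$.
Thus, Green's formula yields $\Av(\Delta\Psi)\le3\bar\kappa/\pi$, and it
remains to use \eqref{eq.curvature} and~\eqref{eq.Betti}.
\end{proof}

\subsection{Symbols}\label{s.symbols}
Following Berezin~\cite{Berezin}, assign to an $(m\times m)$-matrix~$S$ its
\emph{symbol}, which is the function on~$\CE_\tau$ given by
\[
\check S(z):=\frac{(2my)^{1/2}}{m}\,e^{-2\pi my\alpha^2}
\sum_{l,l'}S_{ll'}\,\theta_{m,l}(z)\overline{\theta_{m,l'}(z)}.
\]
For $\nu=(a,b)\in\Z^2$, let $Q_\nu(\tau):=|b\tau-a|^2/y$. This is the squared
length of the character $e(a\alpha+b\beta)$ in the flat metric of area~$1$. We
have
\begin{equation}\label{eq.Fourier}
\begin{gathered}
\check S=\sum_{\nu\in\Z^2}c_\nu(S)\,e^{-\pi Q_\nu/(2m)}\,e(a\alpha+b\beta),\\
c_\nu(S):=\frac1m\sum_{l\in\Z/m}S_{l,l-b}\,e\Bigl(\frac{a(l-b/2)}m\Bigr).
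\end{gathered}
\end{equation}
Indeed, the product of $e^{-2\pi my\alpha^2}$, the $r$-th term of one theta
series, and the conjugate $(r-b)$-th term of the other equals
\[
\exp\bigl(-2\pi myt^2-\pi yb^2/(2m)\bigr)\,e(bxt+b\beta),\qquad
t:=\alpha+(r-b/2)/m.
\]
Multiplying by $e(-a\alpha)$, summing over $r\equiv l\bmod m$, and integrating
over $\alpha\in[0,1]$, we arrive at a Gaussian integral over $t\in\R$, which
gives~\eqref{eq.Fourier}.

The functionals $c_\nu$ \emph{do not depend on}~$\tau$. Furthermore,
$|c_\nu(S)|$ depends on $\nu\bmod m$ only, and Parseval's identity on $\Z/m$
implies that
\begin{equation}\label{eq.Parseval}
m\sum_{\nu\bmod m}|c_\nu(S)|^2=\|S\|^2.
\end{equation}

For $T\ge0$, introduce the set
\[
\HH_T:=\bigl\{\tau\in\HH\bigm|Q_\nu(\tau)\ge\tfrac12e^{-T}
\text{ for all }\nu\ne0\bigr\}.
\]
It is invariant under $\SL(2,\Z)$, and in the standard fundamental domain it is
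given by $y\le2e^T$. In particular, $\HH_0$ occupies more than half of the area
of~$Y$. We show that, over~$\HH_0$, a definite part of the norm of~$\Pi$ is
carried by low frequencies.

\begin{lemma}\label{lem.low}
If $A$ exceeds a certain absolute constant, then, for each $\tau\in\HH_0$,
\[
m\sum_{\nu\ne0}|c_\nu(\Pi)|^2e^{-\pi Q_\nu/m}\ge D/24.
\]
\end{lemma}

\begin{proof}
We work in a fixed fiber, with $dd^c:=\frac i{2\pi}\partial\bar\partial$. Let
$\theta:=(\theta_{m,l})_l$, and let $I$ be the identity matrix. Put
\[
\omega:=dd^c\log\|\theta\|^2=m\,d\mu+dd^c\log\check I,\qquad
f:=\check\Pi/\check I=\|\Pi^\top\theta\|^2/\|\theta\|^2.
\]
One has $|c_\nu(I)|=1$ for $\nu\in m\Z^2$ and $c_\nu(I)=0$ otherwise. Hence,
by~\eqref{eq.Fourier}, the function $\check I$ tends to~$1$ in the $C^2$-norm as
$m\to\infty$, uniformly in $\tau\in\HH_0$. Thus, we can assume that
$\check I\ge\frac12$ and $\omega\le2m\,d\mu$.

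Near a given point, rescale $\theta$ by a holomorphic function so that, at this
point, $\|\theta\|=1$ and $\theta'\perp\theta$. Then
$\partial_zf=\langle\theta',\Pi^\top\theta-f\theta\rangle$, and the squared
norm of the second vector is $f(1-f)$. It follows that
\begin{equation}\label{eq.gradient}
df\wedge d^cf\le f(1-f)\,\omega.
\end{equation}
On the other hand, if $\Phi s_1,\dots,\Phi s_n$ is an orthonormal basis for
$\Phi\cdot\Theta_n(\tau)$, then
$1-f=|\Phi|^2\sum|s_i|^2/\|\theta\|^2$. Hence, $f=1$ on the divisor~$Z$
of~$\Phi$, which has degree $2D$, and $dd^c\log(1-f)\ge[Z]-\omega$ as currents.
Evaluate this inequality on~$f^2$, integrate by parts, and
use~\eqref{eq.gradient}:
\[
2D-\int f^2\omega\le\int f^2\,dd^c\log(1-f)
=\int\frac{2f\,df\wedge d^cf}{1-f}\le2\int f^2\omega.
\]
Thus, $m\int f^2d\mu\ge D/3$ and $m\int\check\Pi^2d\mu\ge D/12$. Expand the last
integral by means of~\eqref{eq.Fourier}. According to~\eqref{eq.rank}, the term
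$\nu=0$ contributes $4D^2/m\le D/24$.
\end{proof}

\subsection{The lower bound}\label{s.lower}
The set of low frequencies changes as $\tau$ moves, and this forces $\Pi$ to
move as well.

\begin{lemma}\label{lem.lower}
For an appropriate absolute constant~$A$, one has $\Av\|\nabla\Pi\|^2\ge D/C$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the disconnected surface whose points are pairs consisting of a
point of~$Y$ and a nontrivial character of the fiber over this point; thus,
$\Sigma=\Gamma(N)\backslash\bigl(\HH\times(\Z^2\smallsetminus0)\bigr)$. For a
function $\phi\ge0$ on~$\Sigma$, put
$\Su(\phi):=m\,\Av\sum_{\nu\ne0}\phi(\tau,\nu)$. Up to a constant factor, this
is the integral of~$\phi$ with respect to the hyperbolic area.

Clearly, $Q$ is a function on~$\Sigma$. The symbol $\check\Pi$ is intrinsic, as
it equals $m^{-1}\sum|s|_m^2$, where $s$ runs over an orthonormal basis for the
orthogonal complement of $\Phi\cdot\Theta_n(\tau)$. Hence,
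by~\eqref{eq.Fourier}, the locally Lipschitz function
$\gamma(\tau,\nu):=|c_\nu(\Pi(\tau))|$ is also well defined on~$\Sigma$.

On each sheet $\HH\times\{\nu\}$, choose a coordinate in which $Q_\nu$ is
proportional to $1/y$ and put $g_s(x+iy):=x+ie^{-s}y$. We obtain a well defined
flow on~$\Sigma$; it has unit speed, and
\[
Q\circ g_s=e^sQ,\qquad\Su(\phi\circ g_s)=e^{-s}\Su(\phi).
\]
Let $W_T(\tau,\nu):=\exp(-\pi e^{-T}Q_\nu/m)$ if $\tau\in\HH_T$ and
$W_T(\tau,\nu):=0$ otherwise. Since each function $\log Q_\nu$ is
$1$-Lipschitz, $W_0\le W_T\circ g_s$ for $0\le s\le T$. Almost everywhere,
\[
\gamma^2\le2\gamma^2\circ g_T+2T\int_0^T|\nabla\gamma|^2\circ g_s\,ds.
\]
Multiplying this by~$W_0$, integrating, and using Lemma~\ref{lem.low}, we get
\begin{equation}\label{eq.Hardy}
D/48\le\Su(W_0\gamma^2)\le
2e^{-T}\Su(W_T\gamma^2)+2T\,\Su(W_T|\nabla\gamma|^2).
\end{equation}

Assume that $A\ge e^{2T}$. Then, for $\tau\in\HH_T$, the squared distance between
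two distinct points of a coset of $m\Z^2$, measured by the form $e^{-T}Q/m$, is
at least $\frac12me^{-2T}\ge\frac12$. Therefore, the sum of~$W_T$ over a coset is
bounded by a constant~$C_1$ independent of $T$, $m$, and~$\tau$. Applying
\eqref{eq.Parseval} to~$\Pi$ and to its two partial derivatives, we conclude
that
\[
\Su(W_T\gamma^2)\le2C_1D,\qquad
\Su(W_T|\nabla\gamma|^2)\le C_1\Av\|\nabla\Pi\|^2.
\]
Now, fix $T$ so that $4C_1e^{-T}\le1/96$, and then fix $A\ge e^{2T}$ large
enough for Lemma~\ref{lem.low}. Then \eqref{eq.Hardy} becomes
$D/96\le2C_1T\,\Av\|\nabla\Pi\|^2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop.norm}}
By Lemmas \ref{lem.upper} and~\ref{lem.lower},
\[
D\le C\bigl(\|\widehat X\|+\|\widehat X\|^2+AD\,h(X)\bigr).
\]
If $h(X)\le1/(2CA)$, at least one of the numbers $\|\widehat X\|$,
$\|\widehat X\|^2$ is not less than $D/(4C)$. Since $D\ge1$, in both cases
$\|\widehat X\|^2\ge c_0D$ for an absolute constant $c_0>0$.\qed

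\section{Proof of Theorems \ref{th.main} and~\ref{th.universal}}\label{S.proof}

\subsection{The set-up}\label{s.setup}
Let $\varepsilon_0$ and~$c_0$ be as in Proposition~\ref{prop.norm}. Fix a prime
$p>12$ and then a number $\varepsilon_1>0$ so that
\begin{equation}\label{eq.constants}
\frac2p+\frac2{\sqrt p}\le\frac{c_0}2,\qquad
p^2\varepsilon_1\le\varepsilon_0,\qquad
\eta:=48p^2\varepsilon_1\le\frac{c_0}{2p^6}.
\end{equation}
Assume that Theorem~\ref{th.universal} fails for this~$\varepsilon_1$, i.e.,
there is an orbit~$X$ with $0<h(X)\le\varepsilon_1$. Choose such an orbit of
the minimal size $D:=|X|$.

We assert that no two points of~$X$ differ by a torsion point $t\ne0$. Indeed,
otherwise $X+t=X$, as $t$ is defined over~$F$. Take an integral matrix~$g$ whose
kernel is generated by~$t$. By Lemma~\ref{lem.isogeny}, the set $[g]X$ is an
orbit of size $D/\delta(g)$ and $h([g]X)=h(X)$, contrary to the choice of~$X$.

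From now on, we consider matrices $g\in\Mat_2(\Z_p)$ with $\delta(g)\le p^2$,
extended by the identity at the other primes. For such a matrix and $t\in\TT$,
the set $X_{g,t}:=[g]X+t$ is an orbit of size~$D$ and height $\delta(g)h(X)$.
(We take for $[1]$ the identity.) Its transform is
\[
f_{g,t}(\xi)=e(\xi t)f(\xi g),\qquad\text{where }f:=\widehat X.
\]
Distinct orbits are disjoint. Hence, Proposition~\ref{prop.norm} and
Lemma~\ref{lem.product} imply that
\begin{gather}
c_0D\le\|f_{g,t}\|^2\le2D,\label{eq.norms}\\
\langle f_{g,t},f_{g',t'}\rangle\le\eta D
\quad\text{unless}\quad X_{g,t}=X_{g',t'}.\label{eq.products}
\end{gather}
Write $\xi_p\in\Z_p^2$ for the $p$-component of $\xi\in\Zh^2$. Applying
\eqref{eq.norms} to $g=\diag(p,p)$, we see that the set where $\xi_p$ is not
primitive carries little of the norm of~$f$:
\begin{equation}\label{eq.imprimitive}
\int_{\xi_p\in p\Z_p^2}|f|^2\le\frac{2D}{p^2}\le\frac12\|f\|^2.
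\end{equation}
All these statements remain valid if $X$ is translated by a torsion point.

\subsection{Reduction of the level}\label{s.descent}
For $k\ge1$, the group $U_k:=1+p^k\Mat_2(\Z_p)$ acts on~$\Zh^2$ from the right.
Since $X$ has some level, $f$ is $U_k$-invariant for all large~$k$. The idea of
minimizing the level over the torsion translates and then using the last
congruence subgroup is borrowed from \cite{AD,AZ}; see also~\cite{Habegger}.
Instead of the $p$-adic congruences of those papers, we use the fact that only
characters of rank one can carry a substantial part of~$f$.

\begin{lemma}\label{lem.descent}
After a translation of~$X$ by a torsion point, $f$ is $U_1$-invariant.
\end{lemma}

\begin{proof}
Assume that $f$ is $U_k$-invariant for some $k\ge2$. It suffices to find a
translate which is $U_{k-1}$-invariant.

Let $\CA$ be the additive group of the $(2\times3)$-matrices $a=(\Lambda\,|\,t)$
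over~$\Fp$, where $t$ is the last column. It acts unitarily on the
$U_k$-invariant functions in $L^2(\Zh^2)$ via
\[
(a\cdot\phi)(\xi):=e(\xi t/p)\,\phi\bigl(\xi(1+p^{k-1}\Lambda)\bigr).
\]
(This is an action because $k\ge2$.) We identify the characters of~$\CA$ with
the $(3\times2)$-matrices~$\chi$ over~$\Fp$, the pairing being
$e(\tr(a\chi)/p)$. Let $S\subset\CA$ be the stabilizer of~$f$. Then
$f=\sum f_\chi$, where $\chi$ runs over the annihilator $S^\perp$ and $f_\chi$ is
in the $\chi$-eigenspace.

First, we show that no single summand is large. The real function
$\psi(a):=\langle a\cdot f,f\rangle$ is well defined on $\CA/S$, and
$\psi(a)\le\eta D$ for $a\ne0$, see~\eqref{eq.products}. Besides, the sum of all
values of~$\psi$ is a positive multiple of $\|f_0\|^2$; hence, it is
non-negative. Using $|\psi|=2\max(\psi,0)-\psi$ and~\eqref{eq.constants}, we get
\[
\sum_{a\in\CA/S,\ a\ne0}|\psi(a)|\le2p^6\eta D+\psi(0)\le2\psi(0).
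\]
By the Fourier inversion on $\CA/S$, it follows that
\begin{equation}\label{eq.flat}
\|f_\chi\|^2\le3\|f\|^2/|S^\perp|\quad\text{for each }\chi\in S^\perp.
\end{equation}

Next, consider the $U_k$-invariant functions supported on the set where $\xi_p$
is primitive. They depend on~$\xi_p$ only through $\xi_p\bmod p^k$. Hence, they
are spanned by the functions that vanish unless $\xi_p\equiv u\bmod p$ and are
equal there to $e(\xi x/p^k)$ times a function of the other components
of~$\xi$. Here, $u\in\Fp^2$ is a nonzero row and $x\in\Z^2$ is a column. On such
a function, $(\Lambda\,|\,t)$ acts via the scalar $e(u(\Lambda x+t)/p)$, i.e.,
via the character
\begin{equation}\label{eq.rank.one}
\chi=\begin{pmatrix}x\\1\end{pmatrix}u.
\end{equation}
In view of~\eqref{eq.imprimitive}, the characters of this form carry at least
half of $\|f\|^2$. Thus, by~\eqref{eq.flat}, they make up at least one sixth of
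the vector space~$S^\perp$.

Each $(2\times2)$-minor of~$\chi$ is a quadratic form on~$S^\perp$ vanishing on
the matrices~\eqref{eq.rank.one}. A nonzero quadratic form vanishes on at most
the fraction $2/p<1/6$ of an $\Fp$-vector space. Therefore, \emph{all} matrices
in~$S^\perp$ have rank at most one. The nonzero members of a linear space of
such matrices have either a common row space or a common column space. Fix a
member as in~\eqref{eq.rank.one} and consider the two cases.

If the rows of all matrices in~$S^\perp$ are multiples of~$u$, then $S$ contains
$(0\,|\,t)$, where $t\ne0$ is such that $ut=0$. By \eqref{eq.norms}
and~\eqref{eq.products}, this implies $X+t/p=X$, which has been ruled out in
\S\ref{s.setup}.

Thus, the columns of all matrices in~$S^\perp$ are multiples of
$\left(\begin{smallmatrix}x\\1\end{smallmatrix}\right)$. Then $S$ contains
$(\Lambda\,|\,{-\Lambda x})$ for each~$\Lambda$, which means that the function
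$e(-\xi x/p^k)f(\xi)$ is $U_{k-1}$-invariant. This function is the transform of
$X-x/p^k$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{th.universal}}\label{s.end}
By Lemma~\ref{lem.descent}, we can assume that $f$ is $U_1$-invariant. As in
Dobrowolski's method~\cite{Dobrowolski}, the contradiction comes from two
images of~$X$ that have different heights but are forced to coincide. Let
\[
g:=\diag(1,p),\qquad g':=\diag(1,p^2),
\]
and write $\xi_p=(\xi_1,\xi_2)$. If $\xi_1$ is a unit, the vectors
$\xi_pg$ and $\xi_pg'$ are primitive and congruent modulo~$p$; hence, they are
in the same $U_1$-orbit and $f_{g,0}(\xi)=f_{g',0}(\xi)$. On the complementary
set $\Omega:=\{\xi_1\in p\Z_p\}$, a change of variables
and~\eqref{eq.imprimitive} give us
\[
\int_\Omega|f_{g,0}|^2=p\int_{\xi_p\in p\Z_p^2}|f|^2\le\frac{2D}p.
\]
Combining this with \eqref{eq.norms} and~\eqref{eq.constants}, we obtain
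\[
\langle f_{g,0},f_{g',0}\rangle\ge
\|f_{g,0}\|^2-\frac{2D}p-\Bigl(\frac{2D}p\Bigr)^{1/2}\|f_{g',0}\|
\ge\frac{c_0D}2>\eta D.
\]
According to~\eqref{eq.products}, the orbits $X_{g,0}$ and $X_{g',0}$ coincide.
Comparing their heights, we get $p\,h(X)=p^2h(X)$, whereas $h(X)>0$.\qed

\subsection{End of the proof of Theorem~\ref{th.main}}\label{s.main}
Identify $\bar K$ with~$\bar F$ over~$\CC$ so that $j(E)=j$, and let
$d:=[K:\CC(j)]$. The curves $E$ and~$\CE$ become isomorphic over an extension
$L\supset KF$ of degree at most~$2$. Under this isomorphism, $\hh_K=d\cdot h$;
besides, $\Kt\subset L$. Considering the action on the values of the Weber
function, we see that the image of $\Gal(\bar K/K)$ in $\Gal(F/\CC(j))$ is
$\pm G/{\pm1}$. Hence, $[K\cap F:\CC(j)]=\iota(E)$ and $[KF:F]=d/\iota(E)$.
It follows that
\[
[F(P):F]\le[L(P):L]\,[L:F]\le\frac{2d}{\iota(E)}\,[\Kt(P):\Kt],
\]
and Theorem~\ref{th.universal} gives the required bound with
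$c:=\varepsilon_1/2$.\qed

\subsection{Proof of Addendum~\ref{ad.sharp}}\label{s.sharp}
Fix a non-isotrivial curve $E/K_0$ and a point $P_0\in E(K_0)$ of infinite
order. Let $K:=K_0(E[N])$ and choose $P$ so that $nP=P_0$. The index of~$E$
over~$K$ is at least $\frac12[K:K_0]$, and the degree $D:=[\Kt(P):\Kt]$ is at
most~$n^2$. Hence,
\[
\hh_K(P)=\frac{[K:K_0]}{n^2}\,\hh_{K_0}(P_0)
\le2\hh_{K_0}(P_0)\,\frac{\iota(E)}D.
\]
The index tends to infinity with~$N$. The degree does not depend on~$N$ and,
by Theorem~\ref{th.main}, tends to infinity with~$n$.

Now, let $E/K$ be a non-isotrivial curve over the function field of a curve
over an algebraically closed field of characteristic $p>0$, and let
$P_0\in E(K)$ be of infinite order. The curve~$E$ is ordinary, so that the
group $E[p^k](\bar K)$ is cyclic of order~$p^k$. The quotient~$E'$ of~$E$ by
this group is defined over~$\Kt$, and the dual isogeny $E'\to E$ is purely
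inseparable of degree~$p^k$. Thus, $j(E)$ is a $p^k$-th power in~$\Kt$ for
each~$k$. It follows that $\Kt$ is algebraic over a perfect field and, hence,
is perfect itself. Consequently, a point~$P$ with $p^kP=P_0$ has degree at
most~$p^k$ over~$\Kt$, whereas $\hh_K(P)=p^{-2k}\hh_K(P_0)$. The product of
these two quantities tends to zero.\qed

\end{document}
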